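# Dispersion for the wave and the Schrödinger equations outside strictly convex obstacles: a proof without Airy functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet wave and Schrödinger flows outside any smooth strictly convex obstacle in $\mathbb R^3$ disperse at the Euclidean rate. This is the main theorem of a 2017 note of Ivanovici and Lebeau. The glancing parametrix is replaced by one energy inequality, obtained by rotating the normal variable into the complex plane.

**Résumé.** Hors d'un obstacle lisse strictement convexe de $\mathbb R^3$, les flots des ondes et de Schrödinger dispersent au taux euclidien. Dans la preuve donnée ici, une inégalité d'énergie remplace la paramétrice de Melrose et Taylor.

## 1. Introduction

In $\mathbb R^3$, the Schrödinger propagator maps $L^1$ to $L^\infty$ with norm $O(|t|^{-3/2})$. The half-wave propagator at frequency $1/h$ does so with norm $O(h^{-3}\min\{1,h/|t|\})$.

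Ivanovici and Lebeau [1] stated that these bounds survive outside a strictly convex obstacle, and sketched the case of waves outside a ball. Radial data had been treated in [4]. The full proof for the ball, due to Ivanovici [2], combines the Melrose–Taylor parametrix with spherical harmonics and Bessel functions. It leaves general obstacles to later work, and we know of no complete proof for them. Waves outside a cylinder are treated in [3]. As in [2], *strictly convex* means that the second fundamental form is positive definite.

**Theorem 1.** *Let $\Theta\subset\mathbb R^3$ be compact, with smooth strictly convex boundary. Let $\Delta$ be the Dirichlet Laplacian in $\Omega=\mathbb R^3\setminus\Theta$, and let $\chi\in C_0^\infty(]0,\infty[)$. For all $h>0$ and $t\neq0$:*

1. $\|\chi(h\sqrt{-\Delta})e^{\pm it\sqrt{-\Delta}}\|_{L^1(\Omega)\to L^\infty(\Omega)}\le Ch^{-3}\min\{1,h/|t|\}$;
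2. $\|e^{it\Delta}\|_{L^1(\Omega)\to L^\infty(\Omega)}\le C|t|^{-3/2}$.

The note [1] also gives counterexamples at the Poisson spot in dimension $d\ge4$. We do not revisit them.

The idea is never to compute the diffracted wave. We approximate the scattered wave by a mirror image of the source. This gives an explicit boundary integral, handled by integration by parts, and a remainder. The energy inequality confines the remainder to small boxes, where the free two-dimensional dispersive estimate applies.

Complex scaling up to the boundary, and the gain it produces, are due to Sjöstrand and Zworski and to Hargé and Lebeau [5, 6], who used them to study resonances. The boundary integral is a corrected Kirchhoff approximation, as in [7]. Its radial integration by parts recalls the Maggi–Rubinowicz formula and [8]. The use of Galilean fields follows Klainerman's method [9]. The passage from Schrödinger to waves is the subordination argument of [10].

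We otherwise use only textbook facts: Stone's formula, layer potentials [11], heat kernel domination and van der Corput's lemma. The exponent $N$ is as large as we please. Derivative bounds are meant up to any prescribed finite order.

## 2. General setting for the flows outside a strictly convex obstacle

### 2.1. Geometry

Let $\Gamma=\partial\Theta$, let $n$ be the unit normal pointing into $\Omega$, and let $W=dn>0$. On $\Gamma$,
$$n(z)\cdot(z-z')\simeq|z-z'|^2,\qquad |n(z)-n(z')|\simeq|z-z'|.\tag{1}$$
Fix $x,y\in\Omega$, at distances $d_x,d_y$ from $\Gamma$. For $z\in\Gamma$ put
$$r_y=|z-y|,\quad p=\frac{z-y}{r_y},\quad H_y=n\cdot(y-z),\quad \alpha=\frac{H_y}{r_y}=-p\cdot n .$$
Define $r_x,H_x$ likewise, and put $q=(x-z)/r_x$ and $\beta=q\cdot n$. We also use
$$r=\min(r_x,r_y),\quad F=r_x+r_y,\quad F_0=\min_\Theta F,\quad D=p-q,\quad L=p+\alpha n .$$
Thus $D$ is the gradient of $F$ in $\mathbb R^3$, and $L$ is tangent to $\Gamma$.

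For a frequency $k\geq1$ set
$$\varepsilon=k^{-1/3},\quad R_y=\varepsilon+\sqrt{d_y}+d_y,\quad M_y=1+\frac{|H_y|}{\varepsilon(r_y+\varepsilon)},\quad \varpi(u)=\min(u,1/u),$$
and similarly $R_x,M_x$. If $u$ is the distance from $z$ to the point of $\Gamma$ nearest to $y$, then (1) gives
$$r_y\simeq d_y+u,\qquad d_y-H_y\simeq(1+d_y)u^2 .\tag{2}$$
Consequently
$$H_y\ge-Cr_y^2,\qquad M_y^{-1}R_y\lesssim r_y+\varepsilon\lesssim M_yR_y.\tag{3}$$

**Lemma 2.**

*(a) For $z,z'\in\Gamma$, one has $|z-z'|\lesssim|\alpha|+|\alpha'|+\min(r_y,r_y')|p-p'|$.*

*(b) The part of $\Gamma$ lying in a ball of radius $\sigma$ and within $Y$ of a line has area $\lesssim\sigma Y$.*

*(c) The part of $\Gamma$ where $|\alpha|\le\mu$ and lying within $Y$ of a line through $y$ has area $\lesssim\mu\min(Y,1)$.*

*Proof.* (a) Suppose $\theta=r_y'/r_y\le1$. By (1),
$$|z-z'|^2\lesssim n\cdot(z-z')+\theta\, n'\cdot(z'-z)=(1-\theta)(H_y'-H_y)+r_y'(n'-n)\cdot(p'-p).$$
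It remains to note that $1-\theta\le|z-z'|/r_y$.

(b) Surface area is monotone under inclusion of convex bodies.

(c) We may assume $\mu\le1$. By (a), the set lies in two balls of radius $C(\mu+Y)$. Hence (b) settles the case $Y\le\mu$, and also the case $\mu\geq1/4$.

Otherwise let $\psi\geq0$ be a cutoff adapted to a ball of radius $C\min(Y,1)$. Let $\theta$ be increasing, with $\theta'=1$ on $[-1,1]$ and $\theta'=0$ outside $[-2,2]$. We have
$$\textstyle\int_\Gamma\operatorname{div}(\psi\,\theta(\alpha/\mu)L)=0,\qquad L\alpha=-WL\cdot L-\alpha|L|^2/r_y,\qquad|\operatorname{div}L|\lesssim1+1/r_y .$$
Since $WL\cdot L\gtrsim1$ where $|\alpha|\le1/2$,
$$\mu^{-1}\int\psi\,\theta'(\alpha/\mu)\lesssim\int\big(|\nabla\psi|+\psi+\psi/r_y\big)\lesssim\min(Y,1).\qquad\square$$

### 2.2. Two oscillatory integrals

Below, $\lambda\simeq k$.

**Lemma 3.**

*(a) Let $V$ be a real vector field on $\Gamma$ such that, on the support of $a(\lambda,z)$,*
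$$|V^j\operatorname{div}V|\lesssim1,\qquad|V^j(kVF)|\lesssim1+k|VF|,\qquad|V^j(k\partial_\lambda)^ia|\lesssim a_0 .$$
*Then $\int e^{i\lambda F}a\,dz=\int e^{i\lambda F}a'\,dz$, where $a'$ is supported in $\operatorname{supp}a$ and $|(k\partial_\lambda)^ia'|\lesssim a_0(1+k|VF|)^{-N}$.*

*(b) Let $b$ be supported in $[k/2,2k]$, with $|(k\partial_\lambda)^ib|\lesssim1$. For $l\ge0$ put $\mathcal I(t)=\int e^{-it\lambda^2+i\lambda l}b\,\lambda\,d\lambda$. Then $\|\mathcal I\|_{L^2}\lesssim k$ and $|\mathcal I(t)|\lesssim k|t|^{-1/2}$. Unless $t\simeq l/k$, also $|\mathcal I(t)|\lesssim k^2(kl+k^2|t|)^{-N}$. In particular,*
$$|\mathcal I(T)|\lesssim|T|^{-3/2}\,l\,\varpi(l/k|T|)\qquad\text{if }kl\gtrsim1.\tag{4}$$

*Proof.* For (a), transpose $N$ times the operator $(1+i\lambda VF)^{-1}(1+V)$, which fixes $e^{i\lambda F}$. For (b), use Plancherel's theorem, van der Corput's lemma and integration by parts. $\square$

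### 2.3. Reduction to one frequency

Let $\Phi_y=e^{i\lambda|\cdot-y|}/(4\pi|\cdot-y|)$. Let $u_y$ be the outgoing solution of $(\Delta+\lambda^2)u_y=0$ equal to $\Phi_y$ on $\Gamma$. The Green function is $G=\Phi_y(x)-u_y(x)$, and
$$u_y(x)=\int_\Gamma\Phi_x\,\partial_n(\Phi_y-u_y)\,dz.\tag{5}$$
For even $\psi$, Stone's formula gives the kernel of $e^{iT\Delta}\psi(\sqrt{-\Delta})$ as
$$\frac1{\pi i}\int_{\mathbb R}e^{-iT\lambda^2}\psi(\lambda)G(\lambda)\lambda\,d\lambda,\qquad G(-\lambda)=\overline{G(\lambda)}.$$
For $\psi\in C_0^\infty(\mathbb R)$ we also have the standard bound
$$|\psi(-\Delta/k^2)(x,x')|\lesssim k^3(1+k|x-x'|)^{-N}.\tag{6}$$
To see it, factor out $e^{\Delta/k^2}$ on both sides, dominate it by the free heat kernel, and use finite speed of propagation for the middle factor.

Take a real $\varphi\in C_0^\infty(]1/2,2[)$ with $\sum_{k\in2^{\mathbb Z}}\varphi(\lambda/k)^2=1$ for $\lambda>0$. Let $\mathcal K_k$ be the kernel of $e^{iT\Delta}\varphi^2(\sqrt{-\Delta}/k)$, and let $k_0$ be a large dyadic constant.

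**Proposition 4.** *If $k\ge\max(k_0,|T|^{-1/2})$, then $|\mathcal K_k(x,y)|\lesssim|T|^{-3/2}b_k(x,y)$, where*
$$b_k=\varpi\Big(\frac{|x-y|}{k|T|}\Big)+\varpi\Big(\frac{F_0}{k|T|}\Big)+\varpi\Big(\frac{R_x+R_y}{k|T|}\Big)+\varpi\Big(\frac{\varepsilon^4}{|T|}\Big)^{1/2}+\frac1{k^2|T|}.$$

**Proposition 4 implies Theorem 1.** Each argument of $\varpi$ decreases geometrically with $k$, so $\sum_kb_k\lesssim1$. If $|T|^{-1/2}\ge k_0$, the remaining frequencies contribute $O(|T|^{-3/2})$ by (6).

Otherwise there remains a fixed even cutoff $\psi\in C_0^\infty$. The free term is then harmless. One integration by parts bounds the contribution of $u_y(x)$ by
$$|T|^{-3/2}\,\|\partial_\lambda(\psi\cdot(u_y(x)-c))\|_{\mathcal FL^1},$$
where $c$ is any constant.

The density $\phi_y=\partial_n(\Phi_y-u_y)$ solves the classical equation
$$(\tfrac12+S'-iS)\phi_y=(\partial_n-i)\Phi_y,$$
where $S$ is the single layer operator and $S'$ its normal derivative [11]. The operator on the left is Fredholm of index zero on $L^1$ and on $L^\infty$. It is injective for every real $\lambda$. Indeed, the single layer potential of a null vector solves a homogeneous impedance problem in $\Theta$, so it vanishes there, and hence in $\Omega$. The $\lambda$-derivatives of this operator have bounded kernels.

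By symmetry assume $d_y\ge d_x$.

- If $d_y\le1$, then $\Phi_x$ and $\phi_y$ are bounded in $L^1(\Gamma)$, and their $\lambda$-derivatives are bounded in $L^\infty(\Gamma)$. By (5), all $\lambda$-derivatives of $u_y(x)$ of positive order are bounded. Take for $c$ the value at $\lambda=0$.
- If $d_y\ge1$, then $u_y(x)=\int e^{i\lambda F}b\,dz/(r_xr_y)$, with $b$ bounded together with its $\lambda$-derivatives. Take $c=0$, and use $1+F\lesssim r_y$ and $\int dz/r_x\lesssim1$.

This proves part 2. With heat kernel domination, it gives $\|e^{(1+i\theta)h^2\Delta}\|_{L^1\to L^\infty}\lesssim h^{-3}(1+|\theta|)^{-3/2}$. Now write
$$\chi(\sqrt E)e^{\pm i(t/h)\sqrt E}=\int m(\theta)e^{-(1+i\theta)E}d\theta .$$
If $|t|\le h$, then $\|m\|_{L^1}\lesssim1$. If $|t|\ge h$, then $|m|\lesssim|t/h|^{-1/2}$ for $|\theta|\simeq|t/h|$, and $|m|\lesssim(|\theta|+|t/h|)^{-N}$ elsewhere. Substituting $E=-h^2\Delta$ gives part 1. $\square$

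**It suffices to prove Proposition 4 when $d_x,d_y\ge\delta/k$,** for a small fixed $\delta$. Indeed,
$$b_k(x',y')\lesssim(1+k|x-x'|+k|y-y'|)\,b_k(x,y),$$
and $\mathcal K_k$ is unchanged by composition on both sides with a suitable operator (6). Let $\Sigma<\infty$ be the supremum of $|\mathcal K_k|/b_k$, and let $\Sigma_\delta$ be its supremum over $d_x,d_y\ge\delta/k$. The layer of width $\delta/k$ along $\Gamma$ fills a fraction $O(\delta)$ of any ball of radius at least $1/k$. Hence $\Sigma\le C\Sigma_\delta+C\delta\Sigma$, and the last term can be absorbed.

From now on, therefore, $kr\gtrsim1$. By Lemma 3(b), the free part of $\mathcal K_k$ is controlled by the first and last terms of $b_k$. (When $k|x-y|\le1$, treat $\sin(\lambda|x-y|)/|x-y|$ as an amplitude of size $k$.) It remains to bound, for both signs of $T$,
$$\int e^{-iT\lambda^2}\varphi(\lambda/k)^2\,u_y(x)\,\lambda\,d\lambda.\tag{7}$$

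### 2.4. Complex scaling

Use the coordinates $z+wn(z)$ in $\Omega$. With $A=I+wW$ and $\mathfrak j=\det A$, the operator $-\Delta-\lambda^2$ becomes
$$P=-\mathfrak j^{-1}\partial_w\,\mathfrak j\,\partial_w-\mathfrak j^{-1}\operatorname{div}(\mathfrak jA^{-2}\nabla)-\lambda^2 ,$$
where $\nabla$ now acts on $\Gamma$. The coefficients are holomorphic in $w$. We put $w=\omega s$, with $\omega=e^{i\pi/4}$ and $s\ge0$.

**Lemma 5.** *The function $u_y$ continues analytically to this ray. The continuation is smooth up to $s=0$, with the same Cauchy data there. It solves $Pu_y=0$, and decays exponentially in $s$ with all its derivatives.*

*Proof.* Represent $u_y$ by single and double layer potentials. In
$$|z+wn-z'|^2=|z-z'|^2+2w\,n\cdot(z-z')+w^2$$
all three coefficients are nonnegative. So for $|\arg w|\le\pi/3$ the right side has modulus $\simeq|z-z'|^2+|w|^2$. The potentials are therefore holomorphic in this sector, and bounded near $w=0$. For $w=\omega s$ and $s$ large, the square root has imaginary part $\gtrsim s$, which gives the decay.

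By Lindelöf's theorem, the limits at $w=0$ along the real axis and along the ray agree. The same argument applies to every Cartesian derivative of $u_y$. $\square$

Let $\tilde s=s/(1+s)$ and $\varsigma=\varepsilon^2+\tilde s$. For $u$ vanishing at $s=0$, define
$$\|u\|_{\mathcal H}^2=\int_\Gamma\int_0^\infty|\partial_su|^2+\varsigma\Big(k^2|u|^2+\frac{|\nabla u|^2}{(1+s)^2}\Big)\,ds\,dz .$$
Then $\|u\|_2\le\varepsilon^2\|u\|_{\mathcal H}$. Hardy's inequality gives $\|u/s\|_2\le2\|u\|_{\mathcal H}$, and by duality $\|f\|_{\mathcal H'}\le2\|sf\|_2$.

**Lemma 6 (energy inequality).** *For $\lambda\simeq k\ge k_0$, one has $\|u\|_{\mathcal H}\lesssim\|Pu\|_{\mathcal H'}$.*

*Proof.* We have
$$P=i\partial_s^2-\operatorname{div}A^{-2}\nabla-\lambda^2+O(1)\partial_s+O(\tilde s(1+s)^{-2})\nabla .$$
Take $m=i+\eta^2\varepsilon^2-\eta\tilde s$, with $\eta>0$ small. Then
$$\operatorname{Re}\iint Pu\,m\bar u=\iint|\partial_su|^2+\operatorname{Re}(mA^{-2})\nabla u\cdot\nabla\bar u+\lambda^2(\eta\tilde s-\eta^2\varepsilon^2)|u|^2+O(\varepsilon^2)\|u\|^2_{\mathcal H}.$$
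The eigenvalues of $A^{-2}$ have modulus $\simeq(1+s)^{-2}$, and argument in $]-\pi/2,0]$ of size $\simeq\tilde s$. Hence $\operatorname{Re}(mA^{-2})\gtrsim\varsigma(1+s)^{-2}$.

Poincaré's inequality on $s\le\varepsilon^2$ gives
$$k^2\varepsilon^2\|u\|_2^2\lesssim\|\partial_su\|_2^2+k^2\iint\tilde s|u|^2 .$$
So the negative term is absorbed when $\eta$ is small, and the error is absorbed when $k_0$ is large. $\square$

### 2.5. A formula for the scattered wave

Put $\mu=|\alpha|+\varepsilon$ and $\ell_y=\min(\mu,r_y)$, and define $s_y$ by $s_y^{-1}=k\mu+(k/r_y)^{1/2}$. Thus
$$1/k\lesssim s_y\le\min(\varepsilon^2,(r_y/k)^{1/2}).$$
Let $\mathcal S(m)$ be the class of functions $e^{i\lambda r_y}c(\lambda,z,s)$ such that, for some fixed $c_0>0$,
$$k^i\ell_y^js_y^l\,|\partial_\lambda^i\nabla^j\partial_s^lc|\lesssim m\,e^{-c_0s/s_y}.$$

**Lemma 7.** *For any $N$ there is $U_y\in\mathcal S(1/r_y)$, equal to $\Phi_y$ at $s=0$, such that*
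$$f_y:=PU_y\in\mathcal S(k^2s_yM_y^{-N}/r_y),\qquad(\partial_n\Phi_y-\partial_wU_y)|_{s=0}\in\mathcal S(k\mu/r_y)|_{s=0}.$$
*Both of these functions are supported in $\{\alpha\ge-C\varepsilon\}$.*

*Proof.* Let $r^\pm=(r_y^2\pm2wH_y+w^2)^{1/2}$ and $\Phi^\pm=e^{i\lambda r^\pm}/(4\pi r^\pm)$. So $\Phi^-$ continues $\Phi_y(z+wn)$, and $\Phi^+$ is its mirror image under $w\mapsto-w$.

Let $\chi_0$ and $\chi_1$ be smooth increasing functions of $H_y/(\varepsilon(r_y+\varepsilon))$, passing from $0$ to $1$ on $[-2,-1]$ and on $[1,2]$ respectively. By (3), $\alpha\ge-C\varepsilon$ on $\operatorname{supp}\chi_0$, and $r_y\gtrsim\varepsilon$ on $\operatorname{supp}(1-\chi_0)$. Let $\kappa$ be a cutoff in $s/\varepsilon^2$, equal to $1$ near $0$. Start with
$$U=(1-\chi_0)\Phi^-+\chi_0\kappa\,\Phi^+ .$$
On the respective supports, $\operatorname{Re}r^\pm\simeq|r^\pm|\simeq r_y+s$, and
$$r^\pm-r_y=\frac{\pm2wH_y+w^2}{r^\pm+r_y},\qquad k\operatorname{Im}r^\pm=k\,\frac{\pm\sqrt2\,sH_y+s^2}{2\operatorname{Re}r^\pm}\ge c\,\frac s{s_y}-C .$$
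The scaled derivatives of $\lambda(r^\pm-r_y)$ are $O((1+s/s_y)^2)$. Hence $U\in\mathcal S(1/r_y)$.

We have $P\Phi^-=0$. The function $\Phi^+$ is annihilated by the reflected operator, which differs from $P$ by $O(s)(\nabla^2,\nabla)+O(1)\partial_s$. The commutator with $\chi_0$ has size $k/\varepsilon$, and lives where $s_y\simeq\varepsilon^2$. The commutator with $\kappa$ has size $\varepsilon^{-2}/s_y$, and lives where $s\simeq\varepsilon^2$. Therefore $PU\in\mathcal S(k^2s_y/r_y)$, with support in $\operatorname{supp}\chi_0$.

On $\operatorname{supp}\chi_1$ we have $k\alpha^3\gtrsim M_y^3$ and $kr_y\alpha^2\gtrsim M_y^2$, so $s_y\simeq1/(k\alpha)$. There,
$$e^{-i\lambda r_y}Pe^{i\lambda r_y}=-(\partial_w^2+\lambda^2\alpha^2)+\mathcal R ,$$
where $\mathcal R$ multiplies symbol bounds by $k^2s_y+k/\ell_y\lesssim s_y^{-2}M_y^{-2}$.

Solve $(\partial_w^2+\lambda^2\alpha^2)c=e^{-i\lambda r_y}PU$ with $c|_{s=0}=0$, using the decaying Green function
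$$(2i\lambda\alpha)^{-1}\big(e^{i\lambda\alpha\omega|s-s'|}-e^{i\lambda\alpha\omega(s+s')}\big).$$
This multiplies symbol bounds by $s_y^2$. Adding $\chi_1e^{i\lambda r_y}c$ to $U$ thus improves the bound on $PU$ by $M_y^{-2}$. (On $\operatorname{supp}\chi_0\cap\operatorname{supp}(1-\chi_1)$ there is nothing to gain, since $M_y\lesssim1$.) Repeat this step $N$ times.

The corrections lie in $\mathcal S(k^2s_y^3/r_y)$. So $\partial_n\Phi_y-\partial_wU_y$ equals $2\chi_0\partial_n\Phi_y$, plus a term of size $k^2s_y^2/r_y\le k\varepsilon/r_y$. $\square$

Define $U_x,f_x$ in the same way. Put $v_y=U_y-u_y$, so that $v_y|_{s=0}=0$ and $Pv_y=f_y$. For the bilinear form $B(u,v)=\iint uv\,\omega\mathfrak j\,ds\,dz$, Green's formula reads
$$B(f_y,U_x)-B(v_y,f_x)=\int_\Gamma\Phi_x\,\partial_wv_y\,dz .$$
Inserting this in (5), we get
$$u_y(x)=\int_\Gamma e^{i\lambda F}a\,dz-B(v_y,f_x),\tag{8}$$
where
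$$e^{i\lambda F}a=\Phi_x(\partial_n\Phi_y-\partial_wU_y)|_{s=0}+\int_0^\infty f_yU_x\,\omega\mathfrak j\,ds .$$
The amplitude $a$ is supported in $\{\alpha\ge-C\varepsilon\}$, and
$$|(k\partial_\lambda)^i\nabla^ja|\lesssim\frac{k\mu}{r_xr_y}\min(\mu,r)^{-j}.\tag{9}$$
Indeed, the $s$-integral has size $k\varepsilon M_y^{-N}/(r_xr_y)$, and each derivative of it costs $1/\min(\varepsilon,r)\lesssim M_y/\min(\mu,r)$.

## 3. Proof of Theorem 1

We show that each term of (8) contributes $O(|T|^{-3/2}b_k)$ to (7).

### 3.1. The boundary integral

We use smooth dyadic partitions in $r_x$ and $r_y$, and write $r\simeq R$ on a cell. Note that
$$LF=\tfrac12|D|^2+\alpha\,n\cdot D.\tag{10}$$

**Long paths: $F\ge C_1F_0$, with $C_1$ large.** Since $F\le F_0+C$, the number $F_0$ is small here. Also $r_x\simeq r_y\simeq F$, and $d_y,|x-y|\le F_0$. By (2) and (3), the quantities $r_y$, $|\alpha|$ and $|p+q|$ are small on $\operatorname{supp}a$. So $LF\ge1$.

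Apply Lemma 3(a) with $V=\min(\varepsilon,R)L$, and then (4). The contribution is
$$\lesssim|T|^{-5/2}\int_\Gamma(k\min(\varepsilon,r))^{-N}dz\lesssim|T|^{-3/2}(k^2|T|)^{-1}.$$

In the remaining region, $F\simeq F_0$. There (4) gives the term $\varpi(F_0/k|T|)$ of $b_k$, provided that after Lemma 3(a)
$$\sum_{\rm cells}\int\frac{k\mu}{R}(1+k|VF|)^{-N}dz\lesssim1.\tag{11}$$
We verify (11) in two regions. Below, $\Pi_p$ is the orthogonal projection onto $p^\perp$.

**The grazing region: $|\alpha|\lesssim\varepsilon$.** Take $V=\ell L$, with $\ell=\min(\varepsilon,R)$. Since
$$LD=\alpha\Pi_pn/r_y+\Pi_q(D+\alpha n)/r_x,$$
we have $|V^jD|\lesssim|D|+\varepsilon$. By (10) and $k\ell\varepsilon^2\le1$, Lemma 3(a) applies, with $1+k|VF|\simeq1+k\ell|D|^2$.

The distance from $z$ to the line $xy$ is $O(R|D|)$. By Lemma 2(b) and (c), the part of the cell where $|D|\le\theta$ has area $\lesssim\ell R\theta$. The cell therefore contributes
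$$\frac{k\varepsilon}R\,\ell R\,(k\ell)^{-1/2}=(\ell/\varepsilon)^{1/2}.$$
This is summable over $R\le\varepsilon$.

For $R\ge\varepsilon$ we have $M_y\lesssim1$ and $M_x\lesssim1+|D|/\varepsilon$. By (3), one spare power of $(1+|D|/\varepsilon)^{-1}$ gives the summable factor $\varpi(R/R_x)+\varpi(R/R_y)$.

**The illuminated region: $\alpha\ge\varepsilon$.** Let $z_0$ minimize $F$ on $\Theta$. If the segment from $y$ to $x$ meets $\Theta$, take its first point in $\Theta$. An index $0$ denotes values at $z_0$. Then $\alpha_0\ge0$, and $D_0=-\gamma_0n_0$ with $\gamma_0\ge0$. Put
$$\zeta=z-z_0,\qquad g=n\cdot\zeta,\qquad g_0=-n_0\cdot\zeta,\qquad\varrho=|\zeta\wedge p_0| .$$
Thus $\varrho$ is the distance from $z$ to the line $yz_0$. Refine the cells dyadically so that $|\zeta|\simeq\rho$ and $\alpha\simeq\mu$. Then $g\simeq g_0\simeq\rho^2$. Set
$$\sigma=\min(\rho,R),\qquad\ell=\min(\mu,\sigma),\qquad\Lambda=(\mu+\rho)\rho/\ell .$$
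The vector field $V_0=\alpha\zeta+gp$ is tangent to $\Gamma$. The point of this choice is that $V_0F$ is a sum of nonnegative terms:
$$V_0F=\alpha Z+\tfrac12g|D|^2,$$
$$Z:=\zeta\cdot D=\tfrac12(r_y+r_{y,0})|p-p_0|^2+\tfrac12(r_x+r_{x,0})|q-q_0|^2+\gamma_0g_0 .$$

*Lemma 3(a) applies to $V=V_0/\Lambda$.* The field $V$ has length $O(\ell)$ and is smooth at scale $\ell$. So it suffices to show $|V^jV_0F|\lesssim V_0F$. We compute
$$V_0p=\frac{\alpha r_{y,0}}{r_y}\Pi_p(p-p_0),\qquad V_0q=\frac{\alpha r_{x,0}}{r_x}\Pi_q(q-q_0)-\frac g{r_x}\Pi_qD .$$
Freeze the scalar weights on the cell, and consider the vector
$$\mathbf v=\big(\sqrt{\mu(r_y+\rho)}\,(p-p_0),\ \sqrt{\mu(r_x+\rho)}\,(q-q_0),\ \rho D\big).$$
It solves a linear system $V_0\mathbf v=\mathbf B\mathbf v$, whose entries are smooth at scale $\ell$. Their sizes are at most $\mu(R+\rho)/R$, $\rho^2/R$, or the geometric mean of these two, and all three are $O(\Lambda)$. Hence $|V^j\mathbf v|\lesssim|\mathbf v|$. The claim follows, because $V_0F$ is a uniformly positive quadratic form in $\mathbf v$, smooth at scale $\ell$, plus $\alpha\gamma_0g_0$.

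*Three geometric inequalities.* We claim that
$$Z\gtrsim\frac{(R+\rho)\varrho^2}{R^2},\qquad\varrho\gtrsim\rho(\alpha_0+\rho),\qquad\mu\sigma\lesssim\rho(\alpha_0+\rho).\tag{12}$$
If $r=r_y$, the first follows from $\varrho\le r_y|p-p_0|$. If $r=r_x$, use
$$\varrho^2=|\zeta\wedge q_0|^2-\gamma_0g_0\,\zeta\cdot(p_0+q_0),\qquad|\zeta\wedge q_0|\le r_x|q-q_0|,$$
together with
$$-\zeta\cdot(p_0+q_0)\le r_x|p_0+q_0|-\tfrac12r_{x,0}|p_0+q_0|^2\lesssim\frac{r_x^2}{r_x+r_{x,0}} .$$

For the second, let $\theta=\zeta\cdot p_0$, so that $|g_0-\theta\alpha_0|\le\varrho$. If $\theta\le0$, this gives $g_0+|\theta|\alpha_0\le\varrho$. If $\theta>0$, then $n\cdot p_0=-(H_y+g)/r_{y,0}\le0$ gives $g\le\varrho$, and hence $\theta\alpha_0\lesssim\varrho$. In both cases we conclude with $\rho\lesssim|\theta|+\varrho$.

The third follows from
$$H_y=H_{y,0}+(n-n_0)\cdot(y-z_0)-g\lesssim(r_y+\rho)(\alpha_0+\rho).$$

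*Summation.* By (12),
$$kVF\gtrsim\frac{k'\varrho^2}R,\qquad k'=\frac{k\mu\ell}{(\mu+\rho)\sigma}.$$
By Lemma 2(b) and (c), the part of the cell where $\varrho\le Y$ has area $\lesssim\ell Y$. So if $\varrho\gtrsim Y$ on the cell, its contribution to (11) is
$$\lesssim\frac{(\mu+\rho)\sigma}Y\,\varpi(X)^{1/2},\qquad X=\frac{k'Y^2}R.\tag{13}$$
We may always take $Y=\rho(\alpha_0+\rho)$.

The pairs $(\rho,R)$ come in three families. Either $R\simeq r_0+\rho$, or $R\ll\rho\simeq r_{x,0}$, or $R\ll\rho\simeq r_{y,0}$. Fix a small constant $c$.

- *Cells with $\mu\ge c\rho$.* Here $k'\simeq k$. By (12), the sum of (13) over $\mu$ is $O(\varpi(X)^{1/2})$, with $X=k\rho^2(\alpha_0+\rho)^2/R$. This $X$ varies geometrically along each family, so the total is $O(1)$.

- *Cells with $\mu<c\rho$.* Now $X$ varies geometrically with $\mu$. Summing over $\mu$ and then over $R$ gives $O(\rho^2/Y)$. This is $O(1)$ for each $\rho$, and is summable over $\rho\le C\alpha_0$.

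  For larger $\rho$, Lemma 2(a) gives $\rho\lesssim r_y|p-p_0|$. If $p\cdot p_0\ge0$ on these cells, we may take $Y=\rho$, and $\sum\rho\lesssim1$. If $p\cdot p_0<0$ at some point, then $r_y,r_{y,0}\lesssim\rho$. By (2), this forces $\rho\simeq\sqrt{d_y}$, which leaves only $O(1)$ values of $\rho$.

This proves (11).

### 3.2. The remainder

For a function $g$ of $\lambda$, put $\check g(t)=\int e^{-it\lambda^2}\varphi(\lambda/k)g\,2\lambda\,d\lambda$. Up to a constant factor, the contribution of $B(v_y,f_x)$ to (7) is
$$\int_{\mathbb R}B\big(\check v_y(t),\check f_x(T-t)\big)\,dt.\tag{14}$$
Let $\mathbf P$ be $P$ with $\lambda^2$ replaced by $i\partial_t$, so that $\mathbf P\check v_y=\check f_y$.

Cover $\mathbb R\times\Gamma$ by boxes of size $\varepsilon^4\times\varepsilon\times\varepsilon$, with centres $(t_c,z_c)$. For one box, evaluate $r_y$ and $M_y$ at $z_c$, and set
$$t_y=|t_c|+\varepsilon^4,\qquad m_y=\frac{k\varepsilon^{1/2}}{(r_y+\varepsilon)^{3/2}},\qquad K_y=M_y+\varpi\Big(\frac{r_y+\varepsilon}{kt_y}\Big)^{-1}+\frac{\max(-t_c,0)}{\varepsilon^4}.$$
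Define $t_x,m_x,K_x$ likewise, with $T-t_c$ in place of $t_c$. Put
$$\Xi=\big((z-z_c)/\varepsilon,\ (t-t_c)/\varepsilon^4,\ s\big).$$
Passing to another box changes $m_y$ and $K_y$ by at most a power of $\langle\Xi\rangle$.

Let $e_1,e_2$ be an orthonormal basis of $T_{z_c}\Gamma$, and use $\xi_j=(z-z_c)\cdot e_j$ as coordinates near $z_c$. Extend $\partial/\partial\xi_j$ to a smooth field $Y_j$ on $\Gamma$. The normalized Galilean fields are
$$J_j=\sigma_y^{-1}\big(2tY_j-i(z-y)\cdot e_j\big),\qquad\sigma_y=t_y/\varepsilon\ge1/k .$$
Define $J_j'$ likewise, with $x$, $T-t$ and $\sigma_x=t_x/\varepsilon$.

**Lemma 8.** *Given $N$, take the exponent in Lemma 7 large enough. There is $N'$ such that, for every product $J^I$ or $J'^I$ of at most $N$ fields,*
$$\|s^{-1}(1+s)^{-N'}J^I\check v_y\|_2\lesssim m_yK_y^{-N},\qquad\|s(1+s)^{N'}J'^I\check f_x(T-\cdot)\|_2\lesssim m_xK_x^{-N}.$$
*The norms are taken over $s>0$ and a fixed dilate of the box.*

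*Proof. The sources.* In the variable $\lambda$, the field $J_j$ acts as
$$-i\sigma_y^{-1}\big(\lambda^{-1}\partial_\lambda Y_j+(z-y)\cdot e_j\big).$$
Applied to a symbol times $e^{i\lambda r_y}$, it multiplies the symbol bounds by
$$\sigma_y^{-1}\Big(\frac{r_y+\varepsilon}{k\varepsilon}+|(z-y)\cdot(e_j-Y_j)|\Big)\lesssim(K_y\langle\Xi\rangle)^C .$$
Here we used that, near $z_c$,
$$(z-y)\cdot(e_j-Y_j)=O\big(|\xi|(|H_y(z_c)|+|\xi|^2)\big).$$

Now work in any box, with that box's own parameters. Since $s_y\le\min(\varepsilon^2,(r_y/k)^{1/2})$, the function $s\,(k^2s_y/r_y)e^{-c_0s/s_y}$ has $L^2_{z,s}$ norm $O(1/(r_y+\varepsilon))$.

By Lemma 3(b) with $l=r_y$, the $L^2$ norm of $\mathcal I$ on a time interval of length $\varepsilon^4$ is $O(k\varepsilon^{1/2}(r_y+\varepsilon)^{-1/2})$. If $K_y-M_y$ is large, then $t\not\simeq r_y/k$ and $kr_y+k^2|t|\gtrsim\varepsilon^{-2}(K_y-M_y)$. We then gain any power of $K_y-M_y$. Lemma 7 provides the powers of $M_y$.

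The same argument for $x$ gives the second estimate, for any $N'$. Summing over boxes gives, for all large $\nu$,
$$\|\langle\Xi\rangle^{-\nu}J^I\check f_y\|_{L^2_t\mathcal H'}\lesssim m_yK_y^{-N}.\tag{15}$$

*Weights.* Suppose that $u$ has its spectrum for $i\partial_t$ in $[k^2/4,4k^2]$. We claim that
$$\|\langle\Xi\rangle^{-\nu}u\|_{L^2_t\mathcal H}\lesssim\|\langle\Xi\rangle^{-\nu}\mathbf Pu\|_{L^2_t\mathcal H'}.\tag{16}$$
In $\mathbf P$, replace $i\partial_t$ by $k^2+k^2\psi(i\partial_t/k^2)$. Choose $\psi\in C_0^\infty$ so that this multiplier is $\simeq k^2$ everywhere, and agrees with $i\partial_t$ on that interval. By Lemma 6 and Plancherel's theorem, the new operator satisfies the unweighted estimate on all functions.

Conjugate it by $\langle\eta\Xi\rangle^{-\nu}$. The differential part changes by
$$O(\eta/\varepsilon)(1+s)^{-2}\nabla+O(\eta)\partial_s+O(\eta/\varepsilon^2).$$
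By Schur's test, the multiplier changes by an operator of norm $O(\eta\varepsilon^{-4})$ on $L^2$. Both changes are $O(\eta)$ from $L^2_t\mathcal H$ to $L^2_t\mathcal H'$. Taking $\eta$ small proves (16).

*Commutators.* Let $\mathcal C$ be the class of operators
$$c\,\partial_s+\sum_{j\le2}c_j\,\varsigma k^{2-j}\nabla^j$$
whose coefficients, and their $\varepsilon\nabla$-derivatives, are bounded by powers of $\langle\Xi\rangle$. These operators map $\mathcal H$ to $\mathcal H'$, with the loss of a power of $\langle\Xi\rangle$. The class is stable under commutation with $J_j$, because $|t|/\sigma_y\lesssim\varepsilon\langle\Xi\rangle$ and $1/\sigma_y\le k$.

Let $\mathbf P_0=-i\partial_t+i\partial_s^2-Y_1^2-Y_2^2$. Then
$$\mathbf P-\mathbf P_0=O(|z-z_c|^2+s)\nabla^2+O(1)\nabla+O(1)\partial_s\in\mathcal C .$$
Also $[\mathbf P_0,J_j]\in\mathcal C$. Indeed, this commutator vanishes near $z_c$, and elsewhere $\langle\Xi\rangle\gtrsim1/\varepsilon$. Thus
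$$\mathbf PJ^I\check v_y=J^I\check f_y+\sum_{|I'|<|I|}C_{I,I'}J^{I'}\check v_y,\qquad C_{I,I'}\in\mathcal C .$$
The fields $J_j$ preserve the time spectrum. So (15), (16) and induction on $|I|$ bound $\|\langle\Xi\rangle^{-\nu}J^I\check v_y\|_{L^2_t\mathcal H}$ by $Cm_yK_y^{-N}$, for $\nu$ large. Hardy's inequality finishes the proof. $\square$

**The contribution of one box.** Insert a partition of unity in (14). Absorb the cutoffs, the Jacobians and the weights of Lemma 8 into the two factors. For fixed $(t,s)$ we then face $\int_{\mathbb R^2}ug\,d\xi$, with $u,g$ supported in $|\xi|\lesssim\varepsilon$. The bounds of Lemma 8 persist.

Write $u=e^{it\Delta_\xi}u_0$, and let $y'$ be the projection of $y$ to the $\xi$-plane. The field $\sigma_yJ_j$ is conjugate to multiplication by $-i(\xi_j-y_j')$. So Cauchy–Schwarz gives
$$\|u_0\|_1\lesssim\sigma_y\sum_{|I|\le2}\|J^Iu\|_2 ,$$
and likewise for $g=e^{i(T-t)\Delta_\xi}g_0$. The free dispersive estimate in $\mathbb R^2$ yields
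$$\Big|\int ug\Big|=\Big|\int(e^{iT\Delta_\xi}u_0)g_0\Big|\lesssim\min\Big(1,\frac\tau{\varepsilon^2}\Big)\sum_{|I|,|I'|\le2}\|J^Iu\|_2\|J'^{I'}g\|_2,\qquad\tau=\frac{t_xt_y}{|T|}.\tag{17}$$
Note also that $t_x+t_y\lesssim(K_x+K_y)(|T|+\varepsilon^4)$. We write $\lesssim_K$ and $\simeq_K$ for bounds that lose a fixed power of $K$.

**Short times: $|T|\le\varepsilon^4$.** On boxes with $K_x+K_y\simeq K$, we have $t_x,t_y\lesssim_K\varepsilon^4$ and $r_x,r_y\lesssim_K\varepsilon$. There are $\lesssim_K1$ such boxes. By (17), each contributes
$$\lesssim_KK^{-N}\varepsilon^{-8}\,\frac{\varepsilon^6}{|T|}=K^{-N}|T|^{-3/2}\Big(\frac{|T|}{\varepsilon^4}\Big)^{1/2}.$$
Summing over dyadic $K$ gives the fourth term of $b_k$.

**Long times: $|T|\ge\varepsilon^4$.** Let $\gamma(t)=y+t(x-y)/T$, and let $o$ be the tangential part at $z_c$ of $z_c-\gamma(t_c)$. Integration by parts gives
$$\int(z-\gamma(t))\cdot e_j\;ug=\frac iT\int\big((T-t)\sigma_y\,(J_ju)\,g+t\sigma_x\,u\,J_j'g\big).$$
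The coefficients on the right are $O(\tau/\varepsilon)$. On the box,
$$(z-\gamma(t))\cdot e_j=o\cdot e_j+O((K_x+K_y)^C\varepsilon).$$
Iterate this identity, and then apply (17) and Lemma 8. The box contributes
$$\lesssim m_xm_y\min(1,\tau/\varepsilon^2)\,K_c^{-N},\qquad K_c=K_x+K_y+\frac{|o|}{\varepsilon+\tau/\varepsilon}.\tag{18}$$

We now count the boxes with $K_c\le K$. Let $\tau_0=\min(R_x,R_y)/k\ge\varepsilon^4$. By (3), on these boxes
$$kt_y\simeq_KR_y,\quad kt_x\simeq_KR_x,\quad k|T|\simeq_KR_x+R_y,\quad\tau\simeq_K\tau_0,\quad m_xm_y\simeq_K\frac{\varepsilon^4}{(\tau_0|T|)^{3/2}}.\tag{19}$$

*Positions.* The normal part of $z_c-\gamma(t_c)$ is $-((T-t_c)H_y+t_cH_x)/T$, which has size $\lesssim_K\tau_0/\varepsilon^2$. So $z_c$ is at distance $\lesssim_K\varepsilon+\tau_0/\varepsilon^2$ from the line $xy$. Moreover $|\alpha|\lesssim_K\varepsilon$ on the box, except for $O(1)$ positions next to $y$. By Lemma 2(c), the number of positions $z_c$ is
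$$\lesssim_K\min(1/\varepsilon,\ 1+\tau_0/\varepsilon^3)\lesssim\tau_0^{1/2}/\varepsilon^2 .$$

*Times.* For fixed $z_c$, we claim that there are $\lesssim_K1+\tau_0/\varepsilon^2$ values of $t_c$. By (19), there are always $\lesssim_K\tau_0/\varepsilon^4$ values. This suffices if $K\varepsilon\gtrsim1$ or $r\lesssim K\varepsilon$.

Otherwise $|\alpha|,|\beta|\le1/2$ at $z_c$. Only $O(K)$ values of $t_c$ fail to satisfy $0\le t_c\le T$. For the others,
$$T|o|\ge\big|(T-t_c)\,r_y\sqrt{1-\alpha^2}-t_c\,r_x\sqrt{1-\beta^2}\big| .$$
The expression inside the modulus is affine in $t_c$, with slope of size $\simeq_KkT$. So $t_c$ lies in an interval of length
$$\lesssim_K(\varepsilon+\tau_0/\varepsilon)/k=\varepsilon^4(1+\tau_0/\varepsilon^2),$$
which proves the claim.

By (18) and (19), the boxes with $K_c\simeq K$ contribute in total
$$\lesssim_KK^{-N}\,\frac{\varepsilon^4}{(\tau_0|T|)^{3/2}}\cdot\frac{\tau_0}{\varepsilon^2}\cdot\frac{\tau_0^{1/2}}{\varepsilon^2}=K^{-N}|T|^{-3/2}.$$
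By (19), such boxes exist only if $\varpi((R_x+R_y)/k|T|)\gtrsim K^{-C}$. Summing over dyadic $K$ gives the third term of $b_k$. This completes the proof of Proposition 4, and hence of Theorem 1. $\blacksquare$
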